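# Global expanding solutions of the Einstein–Euler equations for an isolated gas cloud

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a light, compactly supported, expanding perfect fluid generates a future geodesically complete spacetime that decays to Minkowski space. No symmetry is assumed and the cosmological constant is zero. The result holds for dust and for every adiabatic exponent $\gamma>1$. The density is smooth across the boundary of the cloud, which may have any shape, may rotate, and may expand at any speed below that of light.

## 1. Introduction

We study the Einstein–Euler equations
$$\mathrm{Ric}-\tfrac12Rg=T,\qquad \operatorname{div}T=0,\qquad T=(\rho+p)\,u\otimes u+pg,\qquad g(u,u)=-1, \tag{1.1}$$
with the equation of state
$$p=\rho f(K\rho^{\gamma-1}),\qquad \gamma>1,\quad K\ge0,\quad f\text{ smooth},\quad f(0)=0<f'(0).$$
This includes $p=K\rho^\gamma$ and dust ($K=0$). Put $\kappa=(\gamma-1)/2$, and let $z=\sqrt K\rho^\kappa$ be Makino's variable [16].

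### Previous results

Minkowski space is known to be stable in vacuum [6, 14] and with several matter models, including massive scalar fields [13] and Vlasov matter [8, 15]. For an isolated fluid body without symmetry, the known results are local in time. They are due to Rendall [18] and Brauer–Karp [3] for gases, and to Choquet-Bruhat–Friedrich [5] for dust.

The global results for (1.1) without symmetry are cosmological. They treat a positive cosmological constant [19, 21, 12], dust near the Milne model [9], and, most recently, polytropes with $\gamma<4/3$ near the Einstein–de Sitter universe on $\mathbb T^3$ [1].

For Newtonian gases, global expanding solutions were constructed by Serre [20] and Grassin [10], and with self-gravity in [11, 2]. Parmeshwar, Hadžić and Jang [17] showed that, even with a physical vacuum boundary, no special background solution is needed: small density and an outgoing velocity suffice. On a fixed Minkowski background, Disconzi, Hu and Luo [7] obtained spherically symmetric expanding solutions with a physical vacuum boundary for $1<\gamma\le5/3$.

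To my knowledge, Theorem 1 is the first global existence theorem for (1.1) with asymptotically flat data, a nonzero fluid and no symmetry.

### The result

Let $\Omega\subset\mathbb R^3$ be bounded and open. Call a smooth map $v_*:\Omega\to\mathbb R^3$ **expanding** if $\sup|v_*|<1$ and
$$\Psi_t(y)=t^{-1}y+(1-t^{-1})v_*(y)$$
is an injective immersion for every $t\in[1,\infty]$.

Thus free particles with velocities $v_*$ never meet, and they separate linearly. Among maps with $\sup|v_*|<1$, all strongly monotone maps are expanding, as are all affine maps whose linear part has no eigenvalue in $(-\infty,0]$.

A dilation preserves this condition and changes only $K$ in the equation of state. We may therefore assume that $|y|,|v_*(y)|\le c_0<1$ on $\Omega$. Fix $c_0<c_1<c_2<c_3<1$ and a smooth cutoff $\chi$ equal to $0$ on $[0,c_1]$ and to $1$ on $[c_2,\infty)$.

Initial data on $\mathbb R^3$ consist of a metric $\bar g_{ij}=(1+\chi(r)M/r)\delta_{ij}+\bar h_{ij}$, a second fundamental form $\bar k$, a density $\rho_0\geq0$, and a velocity $v_0$ on $\Omega$, measured relative to the unit normal. Here $r=|x|$. Their size is
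$$\begin{aligned}\mathcal D_N={}&|M|+\sum_{j\le N+1}\|\langle r\rangle^{\lambda-\frac12+j}\nabla^j\bar h\|_{L^2}+\sum_{j\le N}\|\langle r\rangle^{\lambda+\frac12+j}\nabla^j\bar k\|_{L^2}\\&+\|\rho_0\|_{H^{N-1}}+\|\sqrt K\rho_0^\kappa\|_{H^N}+\|v_0-v_*\|_{H^N(\Omega)}.\end{aligned}$$
The data are *smooth* if $\mathcal D_k<\infty$ for all $k$.

**Theorem 1.** Fix $\gamma>1$, $f$, an expanding $v_*$, a compact set $\Omega_0\subset\Omega$, $N\ge12$, $0<\lambda\le\frac14$ and $0<\delta\le\lambda/4$. Put $\sigma=\min\{\frac14,\frac34(\gamma-1)\}$. There are $\varepsilon_0,C>0$, independent of $K$, with the following property.

Let smooth data satisfy the constraint equations, $\operatorname{supp}\rho_0\subset\Omega_0$ and $\mathcal D_N\le\varepsilon\le\varepsilon_0$. Then (1.1) has a smooth solution in wave coordinates on $[1,\infty)\times\mathbb R^3$ with these data at $t=1$. Moreover:

1. The spacetime is future causally geodesically complete.
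2. With $m$ the Minkowski metric,
$$|g-m|+\langle r-t\rangle|\partial g|\le C\varepsilon(t+r)^{-1+\delta}\langle r-t\rangle^{1/2}.$$
3. The flow lines $x(t,y)$, $y\in\Omega_0$, satisfy
$$C^{-1}|y-y'|\le \frac{|x(t,y)-x(t,y')|}{t}\le C|y-y'|,\qquad C^{-1}\rho_0(y)\le t^3\rho(t,x(t,y))\le C\rho_0(y).$$
4. There are $\rho_\infty$ and $v_\infty=v_*+O(\varepsilon)$ such that
$$\|t^3\rho(t,t\,\cdot)-\rho_\infty\|_{H^{N-2}}+\sup_{y\in\Omega_0}|\partial_tx(t,y)-v_\infty(y)|\le C\varepsilon t^{-\sigma}.$$

Such data exist for essentially arbitrary density profiles.

**Proposition 2.** Let $0\le\rho_*\not\equiv0$ be supported in $\Omega_0$, with $\rho_*$ and $\rho_*^\kappa$ smooth. Assume that the total momentum $\int\rho_*v_*(1-|v_*|^2)^{-1}dx$ vanishes. For every small $a>0$ there are smooth solutions of the constraints with $\rho_0=a\rho_*$, and $\mathcal D_N\to0$ as $a\to0$.

The boundary behaviour is the smooth one used in the local theories [18, 3]. Physical vacuum boundaries are not covered, and the decay rates are not claimed to be sharp.

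### Method

The organizing idea is that of [17]. We rescale by the free expansion, which is not itself a solution, and use logarithmic time. Expansion then becomes damping, and the small density makes the forces integrable errors. Near the light cone we follow Lindblad–Rodnianski [14], using the Lie derivatives of [15].

The remaining obstacle is that the decay $\rho\sim t^{-3}$ is available with one derivative fewer than the Einstein equations require. We bend the scaling vector field so that it is tangent to the flow inside the matter, commute with it at top order, and recover the other derivatives elliptically. The use of a material derivative and an elliptic estimate comes from the cosmological works [12, 9, 1]. Here the elliptic estimate degenerates at the light cone, so we couple it to a separate exterior energy.

We use standard hyperbolic and elliptic theory and the facts (3.2)–(3.4) from [14]. All other global estimates are proved below.

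## 2. The reduced system

### 2.1 Free expansion

Set $\tau=\log t$, $\xi=x/t$ and $D=(\partial_\tau,\nabla_\xi)$. Thus $\partial_\tau=S:=t\partial_t+x\cdot\nabla$ and $\nabla_\xi=t\nabla$.

Choose $\theta_0,\theta_1\in C_c^\infty(\Omega;[0,1])$ with $\theta_0=1$ near $\Omega_0$ and $\theta_1=1$ near $\operatorname{supp}\theta_0$. At $\xi=\Psi_t(y)$ define
$$\theta=\theta_0(y),\qquad \bar v=\theta_1(y)v_*(y),$$
and extend both by zero. These are smooth functions of $(1/t,\xi)\in[0,1]\times\mathbb R^3$, supported in $|\xi|\le c_0$. Hence all their $D$-derivatives are bounded. Near $\operatorname{supp}\theta$ we have $\bar v-\xi=(v_*(y)-y)/t$, and so there
$$\partial_t\bar v+\bar v\cdot\nabla\bar v=0,\qquad |D^j(\bar v-\xi)|\lesssim_j t^{-1}. \tag{2.1}$$

### 2.2 The equations

Write $u=X/\ell$, where $X=\partial_t+v\cdot\nabla$ and $\ell^2=-g(X,X)$. Put
$$v=\bar v+V,\qquad W=(z,V),\qquad \Pi=g+u\otimes u,\qquad \omega^i=dx^i-v^idt.$$
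Differentiating $u=X/\ell$ gives
$$\Theta:=\ell\operatorname{div}u=\Pi^\alpha_j\partial_\alpha v^j+\Pi^\alpha_\nu\Gamma^\nu_{\alpha\beta}X^\beta.$$
The functions
$$f_1(z)=1+f(z^2),\qquad f_2(z)=\frac{z^{-2}f(z^2)+(\gamma-1)f'(z^2)}{\kappa f_1(z)}$$
are smooth and positive near $0$. Where $\rho>0$ we have $dp/(\rho+p)=f_2z\,dz$.

Let $h=g-m$ and $\Box_g=g^{\alpha\beta}\partial_\alpha\partial_\beta$. We treat $\rho$ and $z$ as independent unknowns and solve
$$\Box_gh=F(h)(\partial h,\partial h)+\mathcal T,\qquad \mathcal T=-\rho\big(2f_1u\otimes u+(2-f_1)g\big), \tag{2.2}$$
$$X\rho+f_1\rho\Theta=0,\qquad Xz+\kappa f_1z\Theta=0, \tag{2.3}$$
$$XV^i+V\cdot\nabla\bar v^i+\ell^2f_2z\,\omega^i_\mu g^{\mu\alpha}\partial_\alpha z+\theta\,\omega^i_\nu\Gamma^\nu_{\alpha\beta}X^\alpha X^\beta=0. \tag{2.4}$$
Equation (2.2) is the usual reduced Einstein equation, with $F$ quadratic in $\partial h$. Equations (2.3) propagate the relation $z=\sqrt K\rho^\kappa$. Where $\theta=1$, equation (2.4) is the momentum equation contracted with $\omega^i$, by (2.1). We will show that $\theta=1$ near the matter.

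Since $\Pi_{ij}\omega^j_\mu=\Pi_{i\mu}$, the equations for $W$ are symmetrized by
$$B=\operatorname{diag}\big((\kappa f_1)^{-1},\ (\ell^2f_2)^{-1}\Pi_{ij}\big).$$
Both off-diagonal blocks become $z\Pi_i^\alpha\partial_\alpha$. The system is therefore symmetric hyperbolic when $|h|+|W|$ is small.

As in [14], split
$$h=h^0+h^1,\qquad h^0_{\mu\nu}=\chi(r/t)\frac Mr\delta_{\mu\nu}.$$
Let $\mathcal G(\pi)_\mu=m^{\alpha\beta}\partial_\alpha\pi_{\beta\mu}-\frac12\partial_\mu\operatorname{tr}_m\pi$ be the linearized wave gauge operator. A direct computation gives
$$\Box_mh^0=0,\qquad\mathcal G(h^0)=0\qquad\text{for }r\ge c_2t. \tag{2.5}$$

At $t=1$ take
$$g_{ij}=\bar g_{ij},\quad g_{0i}=0,\quad g_{00}=-1+\chi M/r,\quad \partial_tg_{ij}=-2\sqrt{-g_{00}}\,\bar k_{ij},$$
and determine $\partial_tg_{0\mu}$ from the wave gauge condition $g^{\alpha\beta}\Gamma^\mu_{\alpha\beta}=0$. By (2.5), the terms of order $M/r^2$ in $\partial_tg_{0\mu}$ cancel at infinity. Thus $(h^1,\partial_th^1)$ is $O(\varepsilon)$ in the norms used for $(\bar h,\bar k)$. For the fluid take $\rho=\rho_0$, $z=\sqrt K\rho_0^\kappa$ and $V=\theta_0(v_0-v_*)$.

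### 2.3 Local theory

For any field $X=\partial_t+v\cdot\nabla$ with $|v|\le c_3$, the identity $\partial_\alpha=\delta^0_\alpha X+\omega^i_\alpha\partial_i$ gives
$$\partial_\alpha\partial_\beta\phi=\omega^i_\alpha\omega^j_\beta\partial_i\partial_j\phi+O(|\partial X\phi|+|\partial v||\partial\phi|). \tag{2.6}$$
Up to this error, $\Box_g\phi$ equals $a^{ij}\partial_i\partial_j\phi$, where $a^{ij}=\delta^{ij}-v^iv^j+O(|h|)$ is uniformly elliptic.

**Lemma 3.** For small $\varepsilon$, the system (2.2)–(2.4) has a unique local solution for which all the norms
$$M_k=\|\partial h\|_{H^k}+\|W\|_{H^k}+\|\rho\|_{H^{k-1}}$$
are locally bounded. It continues as long as $M_N$ stays bounded and $|h|+|W|$ stays below a fixed small constant. Both $\rho$ and $W$ are supported in $\operatorname{supp}\theta$.

*Proof.* Replace $\rho$ in (2.2) by a spatial mollification. The usual hyperbolic iteration then loses no derivatives and gives a local solution. We bound it independently of the mollifier, using the equations to express higher time derivatives.

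For $k\ge N$ let
$$M_k'=\|\partial h\|_{H^{k-1}}+\|\partial X\nabla^{k-1}h\|_{L^2}+\|W\|_{H^k}+\|\rho\|_{H^{k-1}}.$$
The equation bounds $\|\Box_g\nabla^{k-1}h\|_{L^2}$ in terms of $M_k'$. By (2.6) and the elliptic $H^2$ estimate, $M_k'$ controls $M_k$.

The standard energy estimates bound the growth of the first, third and fourth terms of $M_k'$ in terms of $M_k$. For the second term, commute (2.2) with $X\nabla^{k-1}$. The only term not immediately controlled by $M_k$ contains $X\nabla^{k-1}$ of the mollified density. It is bounded in $L^2$ by Friedrichs' commutator lemma, because $X\rho=-f_1\rho\Theta\in H^{k-1}$.

This gives a uniform existence time and bound for $k=N$. For $k>N$ the estimates are linear in the top norm, with coefficients depending on $M_{k-1}$. Compactness gives a smooth solution and the continuation criterion. The same estimates with $k=1$, applied to the difference of two solutions, give uniqueness.

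Along an integral curve of $X$ starting outside $\operatorname{supp}\theta_0$ we have $\rho=z=0$. On this curve $(x,V)$ solves
$$\dot x=\bar v+V,\qquad \dot V^i=-V\cdot\nabla\bar v^i-\theta\,\omega^i_\nu\Gamma^\nu_{\alpha\beta}X^\alpha X^\beta .$$
The flow of $\partial_t+\bar v\cdot\nabla$ preserves $\operatorname{supp}\theta$. By uniqueness for this ODE, $V=0$ and the curve stays outside $\operatorname{supp}\theta$. These curves fill the complement of $\operatorname{supp}\theta$. ∎

The matter has compact support, so the usual weighted estimates for wave equations show that the weighted norms of $h^1$ remain finite and continuous on the interval of existence.

## 3. Tools and the bootstrap assumption

Put $s=t+r$, $q=r-t$, $L=\partial_t+\partial_r$ and $\underline L=\partial_t-\partial_r$. Complete $L,\underline L$ to a frame by two orthonormal tangents to the spheres. Let $\bar\partial$ denote derivatives along the frame vectors other than $\underline L$, so that $\partial_\alpha=-\frac12L_\alpha\underline L+O(\bar\partial)$. In the metric estimates, indices are moved with $m$.

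For a symmetric tensor $\pi$, let $|\pi|_*$ be the sum of the absolute values of all frame components except $\pi_{\underline L\underline L}$. In $|\partial\pi|_*$ and $|\partial\pi|_{LL}$, components are taken after differentiation.

Define
$$w(q)=\begin{cases}1+(1+q)^{1+2\lambda},&q\ge0,\\1+(1-q)^{-2\lambda},&q\le0.\end{cases}$$
Write $\|\phi\|_w=\|w^{1/2}\phi\|_{L^2(\mathbb R^3)}$, and similarly $\|\phi\|_{w'}$. Since $\lambda+\delta\le\frac12$,
$$w\langle q\rangle^{-1-2\lambda}\lesssim w'\lesssim w\langle q\rangle^{-1},\qquad s^{-1+\delta}\langle q\rangle^{-1/2}w^{1/2}\lesssim t^{-1/2}(w')^{1/2}. \tag{3.1}$$

Let $Z$ range over translations, rotations, boosts and $S$. We use the following inequalities from [14]:
$$s|\bar\partial\phi|+\langle q\rangle|\partial\phi|\lesssim\sum_Z|Z\phi|,\qquad |\pi^{\alpha\beta}\partial_\alpha\partial_\beta\phi|\lesssim|\pi_{LL}||\partial^2\phi|+|\pi||\bar\partial\partial\phi|, \tag{3.2}$$
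$$s\langle q\rangle^{1/2}w^{1/2}|\phi|\lesssim\sum_{|I|\le3}\|Z^I\phi\|_w. \tag{3.3}$$
Also by [14], when the wave gauge condition holds,
$$F_{\mu\nu}=P(\partial_\mu h,\partial_\nu h)+Q_{\mu\nu}(\partial h,\partial h)+G_{\mu\nu}(h)(\partial h,\partial h). \tag{3.4}$$
Here $P(\pi,\pi')=\frac14\operatorname{tr}\pi\operatorname{tr}\pi'-\frac12\pi^{\alpha\beta}\pi'_{\alpha\beta}$. The term $Q$ is a constant linear combination of the standard null forms, each bounded by $|\bar\partial\phi||\partial\psi|+|\partial\phi||\bar\partial\psi|$. The term $G$ is quadratic in $\partial h$, with smooth coefficients vanishing at $h=0$.

In $P$, the component $\pi_{\underline L\underline L}$ multiplies only $\pi'_{LL}$. Hence
$$|P(\pi,\pi')|\lesssim|\pi|_*|\pi'|+|\pi||\pi'_{LL}|. \tag{3.5}$$

**Lemma 4 (Hardy inequalities).** If $\|\langle q\rangle^{-1}\phi\|_w<\infty$, then
$$\|\langle q\rangle^{-1}\phi\|_w\lesssim\|\partial_r\phi\|_w, \tag{3.6}$$
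$$\|s^{-1}\langle q\rangle^{-3/2}\phi\|_{L^2}\lesssim t^{-1/2-\lambda}\|\partial_r\phi\|_{w'}. \tag{3.7}$$

*Proof.* By truncation we may assume that $\phi$ vanishes for large $r$. Let $n(q)=(1+q)^{2\lambda}$ for $q\ge0$ and $n(q)=(1-q)^{-1}$ for $q\le0$. Then $n'\approx w\langle q\rangle^{-2}$ and $n^2/n'\approx w$. Since $\partial_r(r^2n)\ge r^2n'$,
$$\int n'\phi^2r^2dr\le2\int n|\phi||\partial_r\phi|r^2dr .$$
Cauchy–Schwarz gives (3.6).

Since $r/s$ increases with $r$, on each ray we have
$$\frac{r^2}{s^2}\phi^2\le\Big(\int_0^\infty w'|\partial_r\phi|^2r^2dr\Big)\int_r^\infty\frac{dr'}{(t+r')^2\,w'(r'-t)}.$$
The last integral is $\lesssim t^{-1-2\lambda}+t^{-2}\langle q\rangle^{2+2\lambda}\mathbf 1_{q<0}$. Multiply by $\langle q\rangle^{-3}$ and integrate in $r$ and over the sphere. Since $t^{-2+2\lambda}\le t^{-1-2\lambda}$, we obtain (3.7). ∎

Let $\mathcal L_Z$ be the Lie derivative for $Z\ne S$, and let $\mathcal L_S=S$ act on Cartesian components. These derivations annihilate $m$, and each differs from $Z$ by a constant matrix. Put $\hat{\mathcal L}_S=S+2$, and $\hat{\mathcal L}_Z=\mathcal L_Z$ otherwise.

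Let $H=g^{-1}-m^{-1}=-h+O(h^2)$. Write $h_I=\mathcal L^Ih$, and likewise $h_I^0,h_I^1,H_I$. Write $\mathcal T_I=\hat{\mathcal L}^I\mathcal T$. The Leibniz rule gives
$$\hat{\mathcal L}^I\Box_g\pi=\Box_g\mathcal L^I\pi+\sum_{J+J'=I,\ |J|\ge1}H_J^{\alpha\beta}\partial_\alpha\partial_\beta\mathcal L^{J'}\pi. \tag{3.8}$$
Applying $\hat{\mathcal L}^I$ to (3.4) produces terms $P(\partial_\mu h_J,\partial_\nu h_{J'})$, null forms in components of $h_J$ and $h_{J'}$, and cubic terms. In each, the total order of the indices is at most $|I|$. Note also that $|\partial^jh_I^0|\lesssim\varepsilon s^{-1-j}$.

Define
$$\mathcal E[\phi](t)=\sup_{1\le t'\le t}\|\partial\phi(t')\|_w^2+\int_1^t\|\bar\partial\phi\|_{w'}^2dt',$$
$$E_k=\sum_{|I|\le k}\mathcal E[h_I^1],\qquad e_k=\sum_{|I|\le k}\|\partial h_I^1\|_w,\qquad b_k=\sum_{|I|\le k}\|\bar\partial h_I^1\|_{w'}.$$
Assume that on an interval of existence
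$$E_N(t)\le\eta^2t^{2\delta},\qquad \eta=A\varepsilon,\quad A\ge1. \tag{3.9}$$
**All implicit constants below are independent of $A$, provided $\eta$ is small.** We will prove $E_N\lesssim\varepsilon^2t^{2\delta}$.

By (3.3),
$$|\partial h_I^1|\lesssim\eta t^\delta s^{-1}\langle q\rangle^{-1/2}w^{-1/2},\qquad |I|\le N-3. \tag{3.10}$$
Integrate along $\underline L$ from $t=1$, where $|h_I^1|\lesssim\varepsilon s^{-1-\lambda}$, and use (3.2). This gives
$$|h_I|+\langle q\rangle|\partial h_I|+s|\bar\partial h_I|\lesssim\eta s^{-1+\delta}\langle q\rangle^{1/2},\qquad |I|\le N-4. \tag{3.11}$$
The same bound holds for $H_I$ and $h_I^1$. For $h_I^1$ in $q\ge0$, the factor $\langle q\rangle^{1/2}$ improves to $\langle q\rangle^{-\lambda}$.

In the interior we use the norms
$$\|\phi\|_{(k)}=\sum_{j\le k}\|D^j\phi\|_{L^2(|\xi|\le c_3,\,d\xi)}.$$
They obey the usual product and composition estimates for $k\ge3$. On $|\xi|\le c_3$, the fields $D$ and $Z$ are combinations of one another, with coefficients whose $D$-derivatives are all bounded. Since $dx=t^3d\xi$, (3.9) and (3.6) give
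$$\|h\|_{(N+1)}\lesssim\eta t^{-1/2+\delta}\le\eta t^{-1/3}. \tag{3.12}$$
Finally, expressing time derivatives by the equations gives $E_N^{1/2}+\|W\|_{(N)}+\|\rho\|_{(N-1)}\lesssim\varepsilon$ at $t=1$.

## 4. The fluid

**Proposition 5.** Let $\varrho=t^3\rho$. Under (3.9),
$$\|W\|_{(N)}\lesssim\eta t^{-\sigma},\qquad \|\varrho\|_{(N-1)}+t^\sigma\|tX\varrho\|_{(N-1)}\lesssim\varepsilon, \tag{4.1}$$
$$\|\mathcal T_I\|_{L^2}+\|tX\mathcal T_I\|_{L^2}\lesssim\varepsilon t^{-3/2},\qquad |I|\le N-1. \tag{4.2}$$
Moreover, $\theta=1$ near all flow lines from $\Omega_0$, the wave gauge condition holds, and the solution satisfies (1.1).

The bound (4.2) contains $\varepsilon$ rather than $\eta$. This is how the small density closes the argument.

*Proof.* We have $tX=\partial_\tau+(v-\xi)\cdot\nabla_\xi$. On $\operatorname{supp}\theta$, (2.1) gives $X\bar v=V\cdot\nabla\bar v$ and $\nabla_\xi\bar v=\mathrm{Id}+O(t^{-1})$. Hence
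$$t\,\Pi^\alpha_j\partial_\alpha\bar v^j=\operatorname{div}_\xi\bar v+\ell^{-1}u_j\,V\cdot\nabla_\xi\bar v^j=3+O(t^{-1})+O(V). \tag{4.3}$$
Also, $t\Gamma$ is linear in $Dh$, with coefficients smooth in $(\xi,h)$. After multiplication by $t$, the equations for $W$ therefore read
$$\partial_\tau W+(v-\xi)\cdot\nabla_\xi W+z\,\mathcal A^\alpha D_\alpha W+\Lambda W=\mathcal N,\qquad \Lambda=\operatorname{diag}(3\kappa,1,1,1). \tag{4.4}$$
The matrices $\mathcal A^\alpha$ are smooth in $(\xi,h,v,z)$, the matrices $B\mathcal A^\alpha$ are symmetric, and
$$\|\mathcal N\|_{(N)}\lesssim(t^{-1}+\|W\|_{(N)})\|W\|_{(N)}+\|h\|_{(N+1)}$$
as long as $\|W\|_{(N)}$ is small.

Apply $D^j$, $j\le N$, to (4.4). The matrix $\Lambda$ is constant and $v-\xi=V+(\bar v-\xi)$. Thus the commutators are bounded in $L^2$ by $C(t^{-1}+\|W\|_{(N)})\|W\|_{(N)}$. Pair the result with $BD^jW$, and set
$$\mathcal F^2=\sum_{j\le N}\int D^jW\cdot B(\mathrm{Id}+z\mathcal A^0)D^jW\,d\xi\approx\|W\|_{(N)}^2.$$
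Integration by parts produces the coefficients $\partial_\tau B$, $\operatorname{div}_\xi((v-\xi)B)$ and $D_\alpha(zB\mathcal A^\alpha)$. On $\operatorname{supp}\theta$ each is $O(t^{-1}+\eta+\mathcal F)$. Since $B$ is block diagonal, $B\Lambda\ge2\sigma B$. Using (3.12), we get
$$\frac{d\mathcal F}{d\tau}+2\sigma\mathcal F\le C(e^{-\tau}+\eta+\mathcal F)\mathcal F+C\eta e^{-\tau/3}.$$
While $C(\eta+\mathcal F)\le\sigma$, Grönwall's inequality gives $\mathcal F\lesssim\eta e^{-\sigma\tau}$. By continuity this bound holds throughout the interval.

The rescaled density satisfies the homogeneous linear equation
$$\partial_\tau\varrho+(v-\xi)\cdot\nabla_\xi\varrho=(3-f_1t\Theta)\varrho. \tag{4.5}$$
By (4.3), (3.12) and the bound for $W$, its right side has $(N-1)$-norm $\lesssim e^{-\sigma\tau}\|\varrho\|_{(N-1)}$. The transport commutators up to order $N-1$ satisfy the same bound in $L^2$. The transport energy estimate completes the proof of (4.1).

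Now $t^3\mathcal T$ is $\varrho$ times a smooth function of $(h,v,z)$, and this function has bounded $(N)$-norm. Hence $t^3\mathcal T$ and $tX(t^3\mathcal T)$ have $(N-1)$-norm $O(\varepsilon)$. For $j\le N-1$, the commutator $[tX,D^j]$ is controlled by the $(N-1)$-norm. Returning to the variable $x$ gives (4.2).

Write a flow line from $y\in\Omega_0$ as $x(t)=t\Psi_t(y(t))$. Then
$$\dot y=t^{-1}(\nabla\Psi_t)^{-1}V=O(\eta t^{-1-\sigma}). \tag{4.6}$$
So $y(t)$ stays within $C\eta$ of $\Omega_0$, and $\theta=1$ near the flow line.

The Euler equations therefore hold where $\rho>0$. By continuity, $\operatorname{div}T=0$ everywhere. The Bianchi identity now gives the usual homogeneous linear wave equation for $g^{\alpha\beta}\Gamma^\mu_{\alpha\beta}$. Its Cauchy data vanish, by the constraints and our choice of data. Thus the gauge condition and (1.1) hold. ∎

## 5. Improved decay of the metric

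The gauge condition says that $\mathcal G(h)$ is linear in $\partial h$, with coefficients vanishing at $h=0$. Differentiating it gives the first inequality in
$$|\mathcal G(h_I)|\lesssim\sum_{|J|+|J'|\le|I|}|h_J||\partial h_{J'}|\quad(|I|\le N),\qquad |\partial\pi|_{LL}\lesssim|\bar\partial\pi|+|\mathcal G(\pi)|. \tag{5.1}$$
The second holds for every symmetric $\pi$, and follows by contracting $\mathcal G(\pi)$ with $L$.

**Lemma 6.** For $|J|\le N/2$,
$$|\partial h_J|_{LL}\lesssim\eta s^{-3/2+\delta},\qquad |(h_J)_{LL}|\lesssim\eta\langle q\rangle/s, \tag{5.2}$$
$$|\partial h|_*\lesssim\eta/t,\qquad |\partial h_J|\lesssim\eta t^{-1+C\eta}. \tag{5.3}$$
The bounds (5.2) also hold for $H_J$.

*Proof.* The first bound follows from (5.1) and (3.11). For $q\ge0$, the improved form of (3.11) gives
$$|\partial h_J|_{LL}\lesssim\eta s^{-2}(1+s^{2\delta}\langle q\rangle^{-\lambda}).$$
Integrating along $\underline L$ from $t=1$ yields $|(h_J)_{LL}|\lesssim\eta/s$ for $q\ge0$. Continuing into $q<0$ adds at most $C\eta s^{-3/2+\delta}\langle q\rangle$. This proves (5.2). The nonlinear terms of $H_J$ satisfy (5.2) by (3.11).

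Outside the zone $c_3t\le r\le2t$ we have $\langle q\rangle\approx s$, and (5.3) follows from (3.11). Inside the zone there is no matter. Let $\phi$ be a Cartesian component of $h_J$, and put $\psi=r\underline L\phi$. We have
$$r\Box_m\phi=-L\psi+L\phi+r^{-1}\Delta_{S^2}\phi,$$
$$rH^{\alpha\beta}\partial_\alpha\partial_\beta\phi=\tfrac14H_{LL}(\underline L\psi+\underline L\phi)+O(r|H||\bar\partial\partial\phi|).$$
Since $|J|+2\le N-4$, (3.11) gives
$$\big(L-\tfrac14H_{LL}\underline L\big)\psi=-r\Box_g\phi+O(\eta t^{-3/2+\delta}). \tag{5.4}$$
The frame is constant along the integral curves of the vector field on the left. Traced backwards, each curve reaches $t=1$ or the boundary of the zone, where $|\psi|\lesssim\eta$.

Every frame component of $P(\partial_\mu h,\partial_\nu h)$ except the $\underline L\underline L$ component contains a $\bar\partial$ derivative. Thus in the zone
$$|\Box_gh|_*\lesssim|\bar\partial h||\partial h|+|h||\partial h|^2\lesssim\eta^2t^{-3+3\delta}.$$
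Integrating (5.4), and using (3.11) for the $\bar\partial$ derivatives, gives $|\partial h|_*\lesssim\eta/t$.

Let $n_k(t)=t\sup_x\sum_{|J|\le k}|\partial h_J|$, with $n_{-1}=0$. For $|J|\le k\le N/2$, the commutator in (3.8) is $O(\eta t^{-2}n_k)$, by (3.2) and (5.2). For the $P$-terms with a factor of order zero, use (3.5) and the bounds just proved. In the remaining $P$-terms both factors have order less than $k$. Therefore, in the zone,
$$t|\Box_gh_J|\lesssim t^{-1}(\eta n_k+n_{k-1}^2)+\eta t^{-3/2+2\delta}.$$
By (5.4),
$$n_k(t)\lesssim\eta+\int_1^t(\eta n_k+n_{k-1}^2)\frac{dt'}{t'}.$$
Induction and Grönwall's inequality give $n_k\lesssim\eta t^{C\eta}$. ∎

## 6. Energy estimates below top order

**Lemma 7.** For $\phi$ of finite weighted energy,
$$\mathcal E[\phi](t)\lesssim\|\partial\phi(1)\|_w^2+\int_1^t\Big(\frac\eta{t'}\|\partial\phi\|_w^2+\|\Box_g\phi\|_w\|\partial\phi\|_w\Big)dt'. \tag{6.1}$$

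*Proof.* Let
$$\mathcal J^\alpha=g^{\alpha\beta}\partial_\beta\phi\,\partial_t\phi-\tfrac12\delta_0^\alpha g^{\mu\nu}\partial_\mu\phi\,\partial_\nu\phi.$$
Then $-\mathcal J^0\approx|\partial\phi|^2$, and
$$\partial_\alpha\mathcal J^\alpha=\Box_g\phi\,\partial_t\phi+\partial_\alpha H^{\alpha\beta}\partial_\beta\phi\,\partial_t\phi-\tfrac12\partial_tH^{\mu\nu}\partial_\mu\phi\,\partial_\nu\phi,$$
$$\mathcal J^\alpha\partial_\alpha q=\tfrac12|\bar\partial\phi|^2+O\big(|H_{LL}||\partial\phi|^2+|H||\bar\partial\phi||\partial\phi|\big).$$
Integrate $\partial_\alpha(w\mathcal J^\alpha)$. The errors involving $H$ are bounded by a constant times
$$w\Big(\frac{|H_{LL}|}{\langle q\rangle}+|\partial H|_{LL}+|\bar\partial H|\Big)|\partial\phi|^2+w\Big(\frac{|H|}{\langle q\rangle}+|\partial H|\Big)|\bar\partial\phi||\partial\phi|.$$
By (5.2), (3.11) and (3.1), this is $\lesssim\eta t^{-1}w|\partial\phi|^2+\eta w'|\bar\partial\phi|^2$. The last term is absorbed. ∎

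Define $R_I$ by $\Box_gh_I^1=\mathcal T_I+R_I$, and put $e_{-1}=0$.

**Lemma 8.** For $|I|\le k\le N$,
$$\|R_I\|_w\lesssim\eta t^{-1}e_k+\eta t^{-1/2}b_k+\eta t^{-1+C\eta}e_{k-1}+\varepsilon t^{-3/2}, \tag{6.2}$$
$$\|R_I\|_{L^2(r\le c_3t)}\lesssim t^{-1}(e_k+\varepsilon). \tag{6.3}$$

*Proof.* By (3.8),
$$R_I=\hat{\mathcal L}^IF-\hat{\mathcal L}^I\Box_gh^0-\sum_{J+J'=I,\ |J|\ge1}H_J^{\alpha\beta}\partial_\alpha\partial_\beta h^1_{J'}.$$
Split every factor into its $h^0$ and $h^1$ parts. Call a factor *tame* if it is some $h_J^0$, or some $h_J^1$ with $|J|\le N/2$. Tame factors satisfy (3.11) and the bounds of Lemma 6. With $j\le2$ derivatives they are $O(\eta s^{-1+\delta}\langle q\rangle^{1/2-j})$. In each product, all factors other than the highest-order $h^1$ factor are tame.

We first record that
$$\sum_{|J|\le k}\big\||\partial h_J^1|_{LL}\big\|_{w'}\lesssim b_k+\eta t^{-1+\delta}e_k+\varepsilon t^{-1}. \tag{6.4}$$
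To see this, apply (5.1) with $\mathcal G(h_J^1)=\mathcal G(h_J)-\mathcal G(h_J^0)$. By (2.5), $|\mathcal G(h_J^0)|\lesssim\varepsilon t^{-2}\mathbf 1_{r\le c_2t}$, which has $w'$-norm $O(\varepsilon/t)$. The same norm bound holds for the products containing only $h^0$, which are $O(\varepsilon^2s^{-3})$. The other products have $w'$-norm $O(\eta t^{-1+\delta}e_k)$, by (3.1) and (3.6).

We now estimate the terms of $R_I$ in $\|\cdot\|_w$.

*Mass terms.* We have $|\Box_mh_I^0|\lesssim\varepsilon t^{-3}\mathbf 1_{r\le c_2t}$, and products containing only $h^0$ are $O(\varepsilon^2s^{-4})$. Both contribute $O(\varepsilon t^{-3/2})$. The terms $h_J^1\partial^2h_{J'}^0$ contribute $O(\varepsilon t^{-2}e_k)$, by (3.6).

*Cubic terms.* These include the terms from the nonlinear part of $H_J$. Those with an $h^1$ factor are bounded, using (3.2), by
$$C\eta^2s^{-2+2\delta}\sum_{|J|\le k}\big(|\partial h_J^1|+\langle q\rangle^{-1}|h_J^1|\big).$$
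They contribute $O(\eta t^{-1}e_k)$.

*Null forms.* These are bounded by constants times
$$\eta s^{-3/2+\delta}|\partial h_J^1|+\eta s^{-1+\delta}\langle q\rangle^{-1/2}|\bar\partial h_J^1|.$$
By (3.1), they contribute $O(\eta t^{-1}e_k+\eta t^{-1/2}b_k)$.

*The $P$-terms.* If the tame factor has positive order, the other factor has order at most $k-1$. Then (5.3) gives $O(\eta t^{-1+C\eta}e_{k-1})$. If the tame factor has order zero, (3.5) and (5.3) bound the term by a constant times
$$\eta t^{-1}|\partial h_J^1|+\eta s^{-1+\delta}\langle q\rangle^{-1/2}|\partial h_J^1|_{LL}.$$
Now apply (3.1) and (6.4).

*The terms $h_J^{\alpha\beta}\partial_\alpha\partial_\beta h^1_{J'}$, with $|J'|\le k-1$.* If the first factor is tame, (3.2) and (5.2) give $O(\eta t^{-1}e_k)$. Otherwise the second factor is tame, and (3.2) and (3.10) give
$$w^{1/2}\big|(h_J^1)^{\alpha\beta}\partial_\alpha\partial_\beta h^1_{J'}\big|\lesssim\eta t^\delta s^{-1}\langle q\rangle^{-3/2}|(h_J^1)_{LL}|+\eta s^{-3/2+\delta}w^{1/2}\langle q\rangle^{-1}|h_J^1|.$$
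For the first term use (3.7) and (6.4), noting that $\partial_r$ commutes with the frame and $\delta\le\lambda$. For the second use (3.6). This proves (6.2).

In $r\le c_3t$ we have $\langle q\rangle\approx t$, and a tame factor with $j$ derivatives is $O(\eta t^{-j})$. So (6.3) follows directly from (3.2) and (3.6). ∎

For $k\le N-1$, insert (4.2) and (6.2) into (6.1). Use $t^{-1/2}b_ke_k\le b_k^2+e_k^2/t$ and $\int_1^t\varepsilon t'^{-3/2}e_k\,dt'\lesssim\varepsilon E_k(t)^{1/2}$. After absorbing the small terms,
$$E_k(t)\lesssim\varepsilon^2+\eta\int_1^t\big(E_k+t'^{\,C\eta}E_{k-1}\big)\frac{dt'}{t'},\qquad E_{-1}=0.$$
Induction and Grönwall's inequality give
$$E_{N-1}(t)\lesssim\varepsilon^2t^{C\eta}. \tag{6.5}$$

## 7. The top order

The bound (4.2) does not cover $|I|=N$, so this order needs a different argument. Put
$$\mathcal R=(\eta t^{-1}+t^{-1-\sigma})e_N+\eta t^{-1/2}b_N+\varepsilon t^{-1+C\eta}.$$
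By (6.2) and (6.5), $\|R_I\|_w\lesssim\mathcal R$ for all $|I|\le N$.

**Step 1: a scaling field tangent to the flow.** Define
$$\tilde S=S+Y\cdot\nabla,\qquad Y=\theta\,(tv-x).$$
Then $\tilde S=tX$ near the matter and $\tilde S=S$ for $r\ge c_1t$. By (2.1) and (4.1),
$$|\partial^jY|\lesssim t^{1-\sigma-j},\qquad j\le2.$$

Let $|I|=N-1$ and $\phi=h_I^1$, and let $ZI$ denote the index with $Z$ applied last. Since $S\phi=h^1_{SI}$,
$$\Box_g\tilde S\phi=(\tilde S+2)\mathcal T_I+R_{SI}+Y\cdot\nabla R_I+[\Box_g,Y\cdot\nabla]\phi.$$
The first term has norm $O(\varepsilon t^{-3/2})$, by (4.2).

On $\operatorname{supp}Y$ we have $|\partial^2\phi|\lesssim t^{-1}\sum_{|J|\le N}|\partial h_J^1|$. There we also have
$$t|\nabla R_I|\lesssim|R_I|+\sum_Z|\hat{\mathcal L}_ZR_I|,\qquad \hat{\mathcal L}_ZR_I=R_{ZI}+(\mathcal L_ZH)^{\alpha\beta}\partial_\alpha\partial_\beta\phi.$$
Hence $\|Y\cdot\nabla R_I\|_w\lesssim\mathcal R$.

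The commutator is bounded by a constant times
$$(|\partial Y|+|Y||\partial H|)|\partial^2\phi|+|\partial^2Y||\partial\phi|,$$
so its norm is $O(t^{-1-\sigma}e_N)$. We conclude that
$$\|\Box_g\tilde Sh_I^1\|_w\lesssim\mathcal R,\qquad |I|=N-1. \tag{7.1}$$
Let $\tilde E$ and $\tilde e$ be the sums of $\mathcal E[\cdot]$ and $\|\partial\,\cdot\|_w$ over these functions $\tilde Sh_I^1$.

**Step 2: the interior.** Write $\tilde S=t(\partial_t+\tilde v\cdot\nabla)$, with $\tilde v=(1-\theta)\xi+\theta v$. In $r\le c_3t$ we have $|\tilde v|\le c_3$ and $t|\partial\tilde v|\lesssim1$. Apply (2.6) with $\tilde v$ and $\phi=h_I^1$, $|I|=N-1$. This gives
$$t|a^{ij}\partial_i\partial_j\phi|\lesssim t|\Box_g\phi|+|\partial\tilde S\phi|+|\partial\phi|.$$
The matrix $a^{ij}$ is uniformly elliptic and uniformly Lipschitz in $\xi$. The interior $H^2$ estimate in the variable $\xi$, applied to $\phi$ minus its mean, yields
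$$t\|\nabla^2\phi\|_{L^2(r\le c_2t)}\lesssim t\|a^{ij}\partial_i\partial_j\phi\|_{L^2(r\le c_3t)}+\|\nabla\phi\|_{L^2(r\le c_3t)}.$$
By (4.2) and (6.3), $t\|\Box_g\phi\|_{L^2(r\le c_3t)}\lesssim e_{N-1}+\varepsilon$. The other second derivatives of $\phi$ are recovered from (2.6). Together with (3.6) and (6.5), this gives
$$\sum_{|I|\le N}\big\||\partial h_I^1|+t^{-1}|h_I^1|\big\|_{L^2(r\le c_2t)}\lesssim\tilde e+\varepsilon t^{C\eta}. \tag{7.2}$$

**Step 3: the exterior.** Let $\hat E,\hat e,\hat b$ be the sums of $\mathcal E[\cdot]$, $\|\partial\,\cdot\|_w$, $\|\bar\partial\,\cdot\|_{w'}$ over the functions $\chi(r/t)h_I^1$ with $|I|=N$. The cutoff vanishes on the matter, and its derivatives are supported in $r\le c_2t$. By (7.2),
$$\|\Box_g(\chi h_I^1)\|_w\lesssim\mathcal R+t^{-1}\tilde e. \tag{7.3}$$
Since $w'\lesssim1/t$ in $r\le c_2t$, we also have
$$e_N\lesssim\hat e+\tilde e+\varepsilon t^{C\eta},\qquad b_N\lesssim\hat b+b_{N-1}+t^{-1/2}e_N. \tag{7.4}$$

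**Step 4: closing the estimate.** The term $t^{-1}\tilde e$ in (7.3) has no small coefficient, but there is no corresponding term $t^{-1}\hat e$ in (7.1). We therefore give the exterior energy a small weight. For a small constant $\zeta>0$, put
$$\mathbb E=\tilde E+\zeta^2\hat E,$$
and assume $\eta\le\zeta^3$. Then $\tilde e,\ \zeta\hat e\lesssim\mathbb E^{1/2}$. By (6.1), (7.1) and (7.3),
$$\mathbb E(t)\lesssim\varepsilon^2+\int_1^t\Big(\frac\zeta{t'}\mathbb E+\mathcal R\,\mathbb E^{1/2}\Big)dt'.$$
By (7.4) and Young's inequality,
$$\mathcal R\,\mathbb E^{1/2}\lesssim(\zeta t^{-1}+\zeta^{-1}t^{-1-\sigma})\mathbb E+\eta(\hat b^2+b_{N-1}^2)+\zeta^{-1}\varepsilon^2t^{-1+C\eta}.$$
The implicit constants in these two inequalities are independent of $\zeta$.

The term $\eta\int\hat b^2\lesssim\zeta\mathbb E$ is absorbed, and (6.5) bounds $\int b_{N-1}^2$. Since $C\eta\le\zeta$ for small $\zeta$,
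$$\mathbb E(t)\le C_\zeta\varepsilon^2t^\zeta+\int_1^t\big(C\zeta\,t'^{-1}+C_\zeta t'^{-1-\sigma}\big)\mathbb E\,dt'.$$
Grönwall's inequality gives $\mathbb E\le C'_\zeta\varepsilon^2t^{(C+1)\zeta}$. Fix $\zeta$ small, with $(C+1)\zeta\le2\delta$. Then (7.4) and (6.5) give
$$E_N(t)\le C_*\varepsilon^2t^{2\delta},$$
with $C_*$ independent of $A$.

## 8. Proof of Theorem 1

Choose $A$ so large that $A^2\ge2C_*$ and (3.9) is strict at $t=1$. Then choose $\varepsilon_0$ so that $\eta=A\varepsilon$ meets the smallness requirements above.

Section 7 strictly improves (3.9). By (3.9), (3.11) and (4.1), the continuation criterion of Lemma 3 holds on every bounded interval. Hence the solution is global. It solves (1.1) by Proposition 5, and statement 2 follows from (3.11). From now on $\eta\approx\varepsilon$.

**Statements 3 and 4.** In the variables $(\tau,\xi)$, the flow lines from $\Omega_0$ are integral curves of $\theta(v-\xi)$. This field has Lipschitz constant $O(e^{-\sigma\tau})$, which is integrable. Its flow is therefore uniformly bi-Lipschitz. The coefficient on the right of (4.5) is also $O(e^{-\sigma\tau})$, and this gives the two-sided density bound.

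By (4.1),
$$\|\partial_\tau\varrho\|_{H^{N-2}}=\|tX\varrho-(v-\xi)\cdot\nabla_\xi\varrho\|_{H^{N-2}}\lesssim\varepsilon e^{-\sigma\tau}.$$
Thus $\varrho$ converges at the stated rate. By (4.6), $y(t)$ converges at rate $\varepsilon t^{-\sigma}$ to a point $y_\infty=y+O(\varepsilon)$. Since $\dot x=v_*(y(t))+V$, we may take $v_\infty(y)=v_*(y_\infty)$.

**Statement 1.** Let $\mathbf p$ be the affine tangent of a future-directed causal geodesic, and let a dot denote $d/dt$ along it. Then $\mathbf p=\mathbf p^0(1,\dot x)$ with $|\dot x|\le1+C|h|$. The quantity $\mathsf E=-g(\partial_t,\mathbf p)$ is comparable to $\mathbf p^0$.

The $\underline L$ component of $(1,\dot x)$ is $-\dot q/2$. The geodesic equation, (5.3) and (3.11) give, for almost every $t$,
$$\Big|\frac d{dt}\log\mathsf E\Big|\lesssim|\partial_th_{\alpha\beta}\dot x^\alpha\dot x^\beta|\lesssim\frac\varepsilon t+|\partial h||\dot q|\lesssim\frac\varepsilon t+\varepsilon t^{-1/4}\langle q\rangle^{-9/8}|\dot q|.$$
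At $r=0$ this follows from (3.11) alone.

Since $\dot q\le C|h|$, we have $|\dot q|\le-\dot q+2C|h|$. By (3.11), the contribution of $|h|$ is $O(t^{-5/4+\delta})$, which is integrable. The function $\langle q\rangle^{-9/8}$ has a bounded primitive, so integration by parts shows that $\int_1^t t'^{-1/4}\langle q\rangle^{-9/8}\dot q\,dt'$ is bounded.

Therefore $\mathbf p^0(t)\le C_{\mathbf p}\,t^{C\varepsilon}$. The geodesic extends to all $t$, and its affine length $\int^\infty dt/\mathbf p^0$ is infinite once $C\varepsilon\le1$. ∎

## 9. Proof of Proposition 2

We use the conformal method. Let $(\mathsf LU)_{ij}=\partial_iU_j+\partial_jU_i-\frac23\delta_{ij}\operatorname{div}U$, and seek
$$\bar g_{ij}=\varphi^4\delta_{ij},\qquad \bar k=\varphi^{-2}\mathsf LU,\qquad \rho_0=a\rho_*,\qquad z_0=a'\rho_*^\kappa,\qquad v_0=v_*+b,$$
with $b\in\mathbb R^3$. For the moment $a$ and $a'$ are independent parameters. Put $\Xi=f_1(z_0)/(1-\varphi^4|v_0|^2)$. The constraint equations become
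$$-8\Delta\varphi=\varphi^{-7}|\mathsf LU|^2+2a\varphi^5\rho_*\big(\Xi-f(z_0^2)\big),\qquad \operatorname{div}\mathsf LU=a\varphi^{10}\rho_*\Xi\,v_0.$$
We add the equation
$$\int\varphi^{10}\rho_*\Xi\,v_0\,dx=0.$$
For $a=a'=0$, the three equations are solved by $(\varphi,U,b)=(1,0,0)$.

The operators $\Delta$ and $\operatorname{div}\mathsf L$ are isomorphisms from the weighted Sobolev space of order $k\ge2$ and decay rate $r^{-1/2}$ onto the space of order $k-2$ and decay rate $r^{-5/2}$; see [4]. The linearized system is triangular. Its diagonal entries are $-8\Delta$, $\operatorname{div}\mathsf L$, and the positive definite matrix
$$\int\rho_*\Big(\frac{\mathrm{Id}}{1-|v_*|^2}+\frac{2\,v_*\otimes v_*}{(1-|v_*|^2)^2}\Big)dx.$$
The implicit function theorem, with $k=N+4$, gives solutions for small $(a,a')$ that tend to $(1,0,0)$. They are smooth by elliptic regularity. Now set $a'=\sqrt Ka^\kappa$.

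The source in the equation for $U$ is compactly supported, has size $O(a)$, and has mean zero. Hence $U=O(a\langle r\rangle^{-2})$. It follows that $\Delta\varphi=O(a\langle r\rangle^{-6})$, and so at infinity
$$\varphi=1+\frac M{4r}+O(ar^{-2}),\qquad M=O(a).$$
These estimates may be differentiated, each derivative gaining a power of $r$. Thus $\bar h=O(a\langle r\rangle^{-2})$ and $\bar k=O(a\langle r\rangle^{-3})$, with the corresponding bounds on derivatives. The data are smooth, and $\mathcal D_N\to0$ as $a\to0$. ∎

## References

1. L. Bernhardt, D. Fajman, Z. Wyatt, *Nonlinear stability of Einstein–de Sitter universes*, arXiv:2607.09326.
2. X. Blanc, R. Danchin, B. Ducomet, Š. Nečasová, *The global existence issue for the compressible Euler system with Poisson or Helmholtz couplings*, J. Hyperbolic Differ. Equ. 18 (2021).
3. U. Brauer, L. Karp, *Local existence of solutions of self gravitating relativistic perfect fluids*, Comm. Math. Phys. 325 (2014).
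4. Y. Choquet-Bruhat, *General Relativity and the Einstein Equations*, Oxford University Press, 2009.
5. Y. Choquet-Bruhat, H. Friedrich, *Motion of isolated bodies*, Class. Quantum Grav. 23 (2006).
6. D. Christodoulou, S. Klainerman, *The Global Nonlinear Stability of the Minkowski Space*, Princeton University Press, 1993.
7. M. Disconzi, Z. Hu, C. Luo, *On a class of global solutions to 3D free-boundary relativistic Euler equations with a physical vacuum boundary*, arXiv:2601.15010.
8. D. Fajman, J. Joudioux, J. Smulevici, *The stability of the Minkowski space for the Einstein–Vlasov system*, Anal. PDE 14 (2021).
9. D. Fajman, M. Ofner, Z. Wyatt, *Slowly expanding stable dust spacetimes*, arXiv:2107.00457.
10. M. Grassin, *Global smooth solutions to Euler equations for a perfect gas*, Indiana Univ. Math. J. 47 (1998).
11. M. Hadžić, J. Jang, *A class of global solutions to the Euler–Poisson system*, arXiv:1712.00124.
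12. M. Hadžić, J. Speck, *The global future stability of the FLRW solutions to the dust-Einstein system with a positive cosmological constant*, J. Hyperbolic Differ. Equ. 12 (2015).
13. P. LeFloch, Y. Ma, *The Global Nonlinear Stability of Minkowski Space for Self-Gravitating Massive Fields*, World Scientific, 2017; A. Ionescu, B. Pausader, *The Einstein–Klein–Gordon coupled system: global stability of the Minkowski solution*, arXiv:1911.10652.
14. H. Lindblad, I. Rodnianski, *The global stability of Minkowski space-time in harmonic gauge*, Ann. of Math. 171 (2010).
15. H. Lindblad, M. Taylor, *Global stability of Minkowski space for the Einstein–Vlasov system in the harmonic gauge*, Arch. Ration. Mech. Anal. 235 (2020).
16. T. Makino, *On a local existence theorem for the evolution equation of gaseous stars*, in Patterns and Waves, North-Holland, 1986.
17. S. Parmeshwar, M. Hadžić, J. Jang, *Global expanding solutions of compressible Euler equations with small initial densities*, arXiv preprint, April 2019.
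18. A. Rendall, *The initial value problem for a class of general relativistic fluid bodies*, J. Math. Phys. 33 (1992).
19. I. Rodnianski, J. Speck, *The nonlinear future stability of the FLRW family of solutions to the irrotational Euler–Einstein system with a positive cosmological constant*, J. Eur. Math. Soc. 15 (2013).
20. D. Serre, *Solutions classiques globales des équations d'Euler pour un fluide parfait compressible*, Ann. Inst. Fourier 47 (1997).
21. J. Speck, *The nonlinear future stability of the FLRW family of solutions to the Euler–Einstein system with a positive cosmological constant*, Selecta Math. 18 (2012).
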